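\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}

\title{Fixed price 1 is not a coarse invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaiser proved that combinatorial cost $1$ is a coarse invariant of graph sequences. We show that the corresponding property of groups, fixed price $1$, is not a quasi-isometry invariant, and neither is fixed price. These properties are not even determined by the Cayley graph. For every constant $C$ we construct two finitely generated, torsion-free, residually finite groups with isomorphic Cayley graphs, such that every free action of the first has cost $1$, while the Bernoulli shift of the second has cost greater than $C$. The lower bound comes from following the Euler characteristic along a measurable sequence of Stallings foldings.
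\end{abstract}

Cost was introduced by Levitt \cite{Lev} and developed by Gaboriau \cite{Gab00}. Elek \cite{Elek} carried it over to sequences of finite graphs, and Kaiser \cite{Kai} studied this combinatorial cost as an object of coarse geometry. Here we treat the corresponding coarse question for groups. We begin by fixing terminology.

Groups act on a standard probability space $(X,\mu)$ on the right, preserving $\mu$. Null sets are ignored. We write $\R_H$ for the orbit equivalence relation of a subgroup $H$. A graphing $\Phi$ in a relation $\R$ is a countable family of partial Borel bijections $\varphi$ whose edges $(x,\varphi(x))$ lie in $\R$. Its cost is the sum of the measures of the domains, and
\[ \Cost(\R)=\inf\{\Cost(\Phi)\mid \Phi \text{ generates } \R\}. \]
A free action of an infinite group has cost at least $1$. A group has \emph{fixed price} if all its free actions have the same cost, and \emph{fixed price $1$} if this common value is $1$. The \emph{Bernoulli shift} of $\Gamma$ is the action on $[0,1]^\Gamma$ given by $(xg)(h)=x(gh)$. This single action decides whether a finitely generated group has fixed price $1$.

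\begin{theorem}[Ab\'ert, Weiss, \cite{AW}]\label{AW}
Among the free actions of an infinite finitely generated group, the Bernoulli shift has the largest cost.
\end{theorem}

On the finite side, take connected graphs $G_n$ of bounded degree and of size tending to infinity. Their combinatorial cost is the infimum of $\liminf |E(H_n)|/|V(H_n)|$, taken over graphs $H_n$ on the same vertex sets for which the identity maps are uniformly bi-Lipschitz. If $\Gamma$ has fixed price $1$, then all its box spaces and sofic approximations have combinatorial cost $1$ \cite[Theorem 3]{AT}. The latter property is geometric.

\begin{theorem}[Kaiser, \cite{Kai}]\label{kaiser}
Combinatorial cost $1$ is preserved by coarse equivalence of graph sequences.
\end{theorem}

Groups with coarsely equivalent box spaces are quasi-isometric \cite{KV}. This leads to the question whether Theorem \ref{kaiser} reflects a fact about the groups themselves: is fixed price $1$ a quasi-isometry invariant?

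There were good reasons to expect so. Fixed price $1$ implies that the first $\ell^2$-Betti number vanishes \cite{Gab02}, and this vanishing is a quasi-isometry invariant \cite{Soa}. Positive answers to Gaboriau's two problems, on fixed price and on cost versus the first $\ell^2$-Betti number, would have made the two properties equivalent. Moreover, the recent proofs of fixed price $1$ for higher rank lattices \cite{FMW} and direct products \cite{Khe} are geometric in nature, as are the criteria in \cite{BB,Slu}. In October 2026 OpenAI \cite{OAI} gave the first example of a group without fixed price. That example closes the route through $\ell^2$-Betti numbers, but it does not decide the coarse question. We show that the answer is negative, even for groups that share a Cayley graph.

\begin{theorem}\label{main}
For every integer $M\ge1$ there exist torsion-free residually finite groups $\Gamma$ and $\Lambda$, each with a generating set of size $M+7$, such that
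\begin{enumerate}
\item the Cayley graphs of $\Gamma$ and $\Lambda$ are isomorphic as unlabelled graphs;
\item $\Gamma$ has fixed price $1$;
\item $\Lambda$ has a free action of cost $1$, and its Bernoulli shift has cost at least $1+M/24$.
\end{enumerate}
\end{theorem}

Cost is bounded by the number of generators, so the gap has the largest possible order. Both groups act simply transitively on the common Cayley graph, which makes them cocompact lattices in its automorphism group.

\begin{corollary}
Neither fixed price nor fixed price $1$ is a quasi-isometry invariant of finitely generated groups. Neither property passes between cocompact lattices of the same locally compact group.
\end{corollary}

As in \cite{OAI}, our groups have the form $B*_J(J\times\mathbb Z)$ with $B$ free. For such groups the relevant quantity is the relative cost
\[ \delta(\cT;\cS)=\inf\{\Cost(\Phi)\mid \cS\vee\Phi=\cT\} \]
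of a pair of relations $\cS\subset\cT$, where $\vee$ denotes the generated relation. We construct two subgroups $J,J'\le B$ whose partitions into cosets differ by an automorphism of the Cayley tree. Over $J$ the relative cost of the Bernoulli shift is $0$. Over $J'$ we prove the following.

\begin{theorem}\label{relative}
For the Bernoulli shift of $\Lambda=B*_{J'}(J'\times\mathbb Z)$ one has $\delta(\R_B;\R_{J'})\ge M/24$.
\end{theorem}

The groups are defined in Section \ref{groups} and their Cayley graphs are compared in Section \ref{cayley}. The upper bounds are in Section \ref{upper}. Section \ref{compress} recalls from \cite{OAI} how relative cost bounds cost from below. Section \ref{small} contains two estimates for small sets, and in Section \ref{fold} we prove Theorems \ref{relative} and \ref{main}.

The lower bound for relative cost in \cite{OAI} concerns one finitely generated subgroup. It uses random permutations and the Arzhantseva--Ol'shanskii method. We need a bound that is uniform over infinitely many scales, and we obtain it instead from Stallings foldings \cite{Sta}. Pairs of groups with isomorphic Cayley graphs were used before by Dyubina \cite{Dyu} for virtual solvability and by Weilacher \cite{Wei} for Borel chromatic numbers.

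\section{Two residually finite groups}\label{groups}

Fix $M\ge1$ and put $r=150$. Let $B$ be the free group on
\[ S=\{p,q,u,v,t,m,y_1,\dots,y_M\}, \]
where the index of $y$ is read modulo $M$. Let $F=\langle u,v\rangle$.

\begin{lemma}\label{free}
Let $s,s'\in S$ be distinct, let $N\ge1$, and let $h_j=\alpha_js^N\beta_j$, where $\alpha_j$ and $\beta_j$ do not involve $s$. Suppose that the exponent sums of $s'$ in the $\alpha_j$ are positive and pairwise distinct, and that the same holds for the $\beta_j$. Then the $h_j$ freely generate a free group.
\end{lemma}
\begin{proof}
In a reduced product of the $h_j^{\pm1}$, consecutive syllables $s^{\pm N}$ are separated by $(\beta_i\alpha_j)^{\pm1}$, or by $\beta_i\beta_j^{-1}$ or $\alpha_i^{-1}\alpha_j$ with $i\ne j$. Each of these has non-zero exponent sum in $s'$. So no syllable $s^{\pm N}$ cancels.
\end{proof}

We call the words $u^jvu^j$ with $j\ge1$ \emph{connectors}. By the lemma they form a free family.

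An \emph{address} is a positive word in $p$ and $q$. The addresses form a rooted binary tree, whose $k$-th level we denote by $Q_k$. Since $F$ is residually a finite $2$-group, it has a descending chain of normal subgroups $F_k$ of index $2^k$ with trivial intersection. We identify the coset tree of this chain with the tree of addresses. This gives a right action $a\mapsto a^g$ of $F$ by tree automorphisms, in which every $a\in Q_k$ has stabiliser $F_k$.

We now construct two families of words, $\sigma$ and $\sigma'$, in stages $n=1,2,\dots$. Let $J_n$ be generated by $u$, $v$ and the words $\sigma$ of the stages before $n$. Define $J_n'$ in the same way with the words $\sigma'$. Put $N_0=k_0=1$. At stage $n$ we make four choices, in this order.
\begin{enumerate}
\item[(a)] By M.~Hall's theorem \cite{Hall}, there is a finite quotient $B_n$ of $B$ in which every element of length at most $n$ outside $J_n$ stays outside the image of $J_n$, and likewise for $J_n'$. Put $N_n=N_{n-1}|B_n|$.
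\item[(b)] A \emph{pattern} is a tuple $(\tau;c_1,\dots,c_r)$, where $\tau\in\{t,m,y_1,\dots,y_M,*\}$ and the $c_i$ are connectors. Choose a set $\cP_n$ with $n^{r+1}$ patterns for each value of $\tau$. No connector is to be used twice in the whole construction. Let $\cC_n$ be the set of connectors used in $\cP_n$.
\item[(c)] Choose $k_n>k_{n-1}$ so that the Schreier graph of $\langle\cC_n\rangle$ on $Q_{k_n}$, with generators $\cC_n$, has girth greater than $2M\exp(4|\cC_n|+3)$. This is possible because $\cC_n$ is a free family and $\bigcap F_k=\{1\}$.
\item[(d)] Put $\ell_n=384\cdot2^n\cdot r\,|\cP_n|\,|Q_{k_n}|$.
\end{enumerate}
Write $N=N_n$. For $a\in Q_{k_n}$ we set
\[ w(a)=\prod_{j=1}^{M\ell_n}\left(t^{jN}\,y_j^{N}\,t^{jN}\,a\,m^{N}a^{-1}\right). \]
We put $h(\tau,a)=\tau^N$ if $\tau\ne*$, and $h(*,a)=bm^Nb^{-1}$, where $b$ is the first letter of $a$. For $P=(\tau;c_1,\dots,c_r)\in\cP_n$ and $a\in Q_{k_n}$, the words of stage $n$ are
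\begin{align*}
\sigma(P,a)&=h(\tau,a)\;c_1\,w(a)\;c_2\,w(a)\cdots c_r\,w(a),\\
\sigma'(P,a)&=h(\tau,a)\;c_1\,w(a_1)\;c_2\,w(a_2)\cdots c_r\,w(a_r),\qquad a_i=a^{c_1\cdots c_i}.
\end{align*}
These words are reduced as written. Letters other than $p$ and $q$ occur in them with positive exponents only.

\begin{definition}
Let $J=\bigcup_n J_n$ and $J'=\bigcup_n J_n'$. We define
\[ \Gamma=\langle B,z\mid [z,J]=1\rangle,\qquad \Lambda=\langle B,z\mid [z,J']=1\rangle. \]
\end{definition}

Thus $\Gamma=B*_J(J\times\langle z\rangle)$, and similarly for $\Lambda$. Both groups are generated by the $M+7$ elements of $S\cup\{z\}$.

\begin{lemma}\label{rf}
The groups $\Gamma$ and $\Lambda$ are torsion-free and residually finite.
\end{lemma}
\begin{proof}
They are HNN extensions of a free group, hence torsion-free. We prove residual finiteness for $\Gamma$; the argument for $\Lambda$ is the same.

From stage $n$ on, the words $h(\tau,a)$ and $w(a)$ are products of $N_n$-th powers, so they are trivial in $B_n$. Connectors lie in $J_n$. Hence $J$ and $J_n$ have the same image in $B_n$. By (a), every element of $B\setminus J$ is therefore separated from $J$ in some $B_n$.

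Write a non-trivial element of $\Gamma$ as $b_0z^{i_1}b_1\cdots z^{i_l}b_l$ with all $i_j\ne0$ and $b_1,\dots,b_{l-1}\notin J$, and with $b_0\ne1$ if $l=0$. Some finite quotient $\overline B$ of $B$ preserves these conditions. By Britton's lemma the element survives in $\langle\overline B,z\mid[z,\overline J]=1\rangle$. This group is virtually free and thus residually finite.
\end{proof}

\section{The Cayley graphs are isomorphic}\label{cayley}

We realise $\Gamma$ and $\Lambda$ as two complements of a vertex stabiliser in a larger group. We will use the following observation. Suppose that $U$ is a subgroup and $A,A'$ are symmetric subsets of some group. Then
\begin{equation}\label{cosets}
UAU=AU=A'U\quad\Longrightarrow\quad \langle A,U\rangle=\langle A\rangle U=\langle A'\rangle U.
\end{equation}
Indeed, $A^kU$ is invariant under left multiplication by $U$, and induction then gives $A^kU=(A')^kU$ for all $k$.

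\begin{theorem}\label{iso}
The graphs $\Cay(\Gamma,S\cup\{z\})$ and $\Cay(\Lambda,S\cup\{z\})$ are isomorphic.
\end{theorem}
\begin{proof}
Let $T$ be the Cayley tree of $\langle p,q\rangle$, with its edge orientations but without its labels. Its automorphism group $\Aut(T)$ contains $\langle p,q\rangle$, acting by left translations. Let $U\le\Aut(T)$ be the stabiliser of the vertex $1$. It preserves each $Q_k$. Every vertex of $T$ has two incoming and two outgoing edges, so every automorphism of the rooted tree of addresses extends to an element of $U$.

The normal closure $L$ of $S\setminus\{p,q\}$ in $B$ is free on the elements $asa^{-1}$, where $a\in\langle p,q\rangle$ and $s\in S\setminus\{p,q\}$. We let $\theta\in\Aut(T)$ act on $L$ by $asa^{-1}\mapsto\theta(a)s\theta(a)^{-1}$. The group $G=L\rtimes\Aut(T)$ contains $B=L\rtimes\langle p,q\rangle$. We have $G=BU$ and $B\cap U=\{1\}$. An element $\theta\in U$ commutes with $S\setminus\{p,q\}$ and satisfies
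\[ \theta\,w(a)\,\theta^{-1}=w(\theta(a)),\qquad \theta\,\sigma(P,a)\,\theta^{-1}=\sigma(P,\theta(a)). \]
In particular $U$ normalises $J$. For $s\in\{p,q\}^{\pm1}$ we have $\theta sU=\theta(s)U$, and so $US^{\pm1}U=S^{\pm1}U$. Joining $gU$ to $gsU$ for $s\in S^{\pm1}$ therefore defines a $G$-invariant graph on $G/U$. The map $b\mapsto bU$ identifies it with the tree $\Cay(B,S)$.

Since $F$ is free, we can choose a homomorphism $g\mapsto\theta_g$ from $F$ to $U$ with $\theta_g(a^g)=a$ for all addresses $a$. Define a homomorphism $\iota:B\to G$ by
\[ \iota(u)=u\theta_u,\qquad\iota(v)=v\theta_v,\qquad\iota(s)=s\ \text{ for the other } s\in S. \]
Then $\iota(s)U=sU$ for all $s\in S^{\pm1}$. So $b\mapsto\iota(b)U$ is a covering map from $\Cay(B,S)$ to the tree $G/U$, and hence a bijection. In particular $\iota$ is injective and $\iota(B)\cap U=\{1\}$.

We have $\iota(c)=c\,\theta_c$ for $c\in F$. Moving the factors $\theta_{c_i}$ to the right gives
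\[ \iota(\sigma'(P,a))=\sigma(P,a)\,\theta_P,\qquad\text{where }\theta_P=\theta_{c_1\cdots c_r}. \]
The inverse of this element is $\sigma(P,\theta_P^{-1}(a))^{-1}\theta_P^{-1}$, and $\theta_P$ does not depend on $a$. So \eqref{cosets} applies to the symmetrised generating sets of $J$ and $\iota(J')$, and gives $JU=\iota(J')U$. It follows that
\[ B\cap JU=J,\qquad \iota(B)\cap JU=\iota(J'). \]

Now form the HNN extension $\widehat G=\langle G,z\mid[z,JU]=1\rangle$. By Britton's lemma and the last display,
\[ \langle B,z\rangle\cong\Gamma,\qquad\langle\iota(B),z\rangle\cong\Lambda, \]
and these subgroups meet $G$ in $B$ and $\iota(B)$ respectively. So both meet $U$ trivially. Applying \eqref{cosets} to their generating sets shows that both are transitive on $\widehat G/U$. Join $gU$ to $gsU$ for $s\in(S\cup\{z\})^{\pm1}$. The orbit maps identify both Cayley graphs with the resulting graph on $\widehat G/U$.
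\end{proof}

\section{$\Gamma$ has fixed price 1}\label{upper}

The following standard argument goes back to \cite{Gab00}. By the \emph{$g$-edges} we mean the pairs $(x,xg)$.

\begin{lemma}\label{cheap}
Consider a free action and group elements $g,h$, where $h$ has infinite order. If a relation contains all $h$-edges and all $g^{-1}hg$-edges, then all $g$-edges can be generated from it at arbitrarily small additional cost.
\end{lemma}
\begin{proof}
By the marker lemma \cite{KM} there is a set $\Omega$ of arbitrarily small measure that meets every $\langle h\rangle$-orbit. Add the $g$-edges that start in $\Omega$. If $xh^i\in\Omega$, then $x$ is connected to $xh^i$, then to $xh^ig=xg(g^{-1}hg)^i$, and then to $xg$.
\end{proof}

In $\sigma(P,a)$ the same word $w(a)$ occurs in every position, whatever the pattern. So one sparse set of $w(a)$-edges can serve all patterns at once.

\begin{theorem}\label{price}
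The group $\Gamma$ has fixed price $1$, and $\Lambda$ has a free action of cost $1$.
\end{theorem}
\begin{proof}
Let $X$ be the Bernoulli shift of $\Gamma$. Fix a stage $n$ and write $N=N_n$ and $k=k_n$. Start with all $z$-edges. By Lemma \ref{cheap}, applied to each generator of $J$ with $h=z$, we obtain $\R_J$ at an additional total cost of at most $1/n$. In particular all connector edges are now available.

Let $\Omega=\{x\mid x(1)<1/n\}$. For the two addresses $a=p^k$ and $a=q^k$, add the $w(a)$-edges that start in $\Omega$. This costs $2/n$.

Fix $\tau$ and one of these two addresses, and put $h=h(\tau,a)$. For each pattern $P=(\tau;c_1,\dots,c_r)\in\cP_n$, let $g_{P,i}$ be the prefix of $\sigma(P,a)$ that ends with $c_i$. Suppose that $xg_{P,i}\in\Omega$ for $i=1,\dots,r$. Then $xh$ is connected to $x\sigma(P,a)$, and hence to $x$. The elements $g_{P,i}$ are pairwise distinct, so the events $xg_{P,i}\in\Omega$ are independent. The set of $x$ that are not connected to $xh$ therefore has measure at most
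\[ (1-n^{-r})^{n^{r+1}}\le\exp(-n). \]

At a cost of at most $(M+4)\exp(-n)$ we can thus complete the edges of all the elements
\[ t^N,\quad m^N,\quad y_1^N,\dots,y_M^N,\quad pm^Np^{-1},\quad qm^Nq^{-1}. \]
Lemma \ref{cheap} then gives the edges of $t,m,y_1,\dots,y_M,p,q$ at a further cost of at most $1/n$. We have generated $\R_\Gamma$, so
\[ \Cost(\R_\Gamma)\le1+4/n+(M+4)\exp(-n). \]
Let $n\to\infty$ and apply Theorem \ref{AW}.

For $\Lambda$ we take the product of its Bernoulli shift with the compact group $\varprojlim F/F_k$. Here $\Lambda$ acts on the second factor through the retraction $\Lambda\to F$ that kills all generators except $u$ and $v$. We repeat the argument, but at a point $(x,\xi)$ with $x\in\Omega$ we add the $w(a^\xi)$-edges for $a=p^k,q^k$. The path labelled $\sigma'(P,a^\xi)$ from $(x,\xi)$ reads each of its $r$ long subwords at a point where exactly this type of edge is offered. The two addresses $a^\xi$ have different first letters, so the same $M+4$ elements occur. The estimate is unchanged.
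\end{proof}

\section{Cost$-1$ bounds the relative cost}\label{compress}

The two results of this section are due to OpenAI \cite[Sections 3 and 4]{OAI} and build on Gaboriau's deployment of graphings \cite{Gab00}. We include short proofs so that the argument is complete.

\begin{remark}\label{finite}
Suppose that $H$ is finitely generated and that $\R_H$ is an increasing union of relations $\R_j$. Then the measure of the set of generator edges missing from $\R_j$ tends to $0$. So, at an arbitrarily small increase in cost, a generating graphing can be replaced by finitely many restrictions of group elements. In the same way, a graphing that generates $\R_H$ relative to a subgroup can be taken finite, and such that only finitely many generators of the subgroup are needed.
\end{remark}

For a measure-preserving relation $\cS$ on a finite measure space $(V,\nu)$, put $\kappa(\cS)=\int|[x]_{\cS}|^{-1}d\nu(x)$.

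\begin{lemma}[\cite{OAI}]\label{kappa}
If $\cS\subset\cS'\subset\cT$, then $\delta(\cT;\cS')\le\delta(\cT;\cS)-\kappa(\cS)+\kappa(\cS')$.
\end{lemma}
\begin{proof}
Let $V_\infty$ be the union of the infinite $\cS$-classes, and let $D$ be a transversal for the finite ones. Then $\nu(D)=\kappa(\cS)$. Suppose that $\cS\vee\Phi=\cT$. After moving endpoints within their $\cS$-classes, we may assume that $\Phi$ lives on $V_\infty\cup D$.

Fix $\epsilon>0$. By the marker lemma there is $D'\subset D$ with $\nu(D')\le\kappa(\cS')+\epsilon$ such that $V'=V_\infty\cup D'$ meets every $\cS'$-class. Each point of $D\setminus D'$ is joined to $V'$ by a $\Phi$-path. Let it select the first edge of a shortest such path. The selected edges form a forest of cost $\nu(D\setminus D')$, rooted in $V'$. Contract this forest onto $V'$. The remaining edges generate $\cT|_{V'}$ together with $\cS|_{V'}$. Hence they generate $\cT$ together with $\cS'$, and their cost is at most $\Cost(\Phi)-\kappa(\cS)+\kappa(\cS')+\epsilon$.
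\end{proof}

\begin{theorem}[\cite{OAI}]\label{amalgam}
Every free action of $\Lambda$ satisfies $\Cost(\R_\Lambda)\ge1+\delta(\R_B;\R_{J'})$.
\end{theorem}
\begin{proof}
Write $\Lambda=B*_{J'}H$ with $H=J'\times\langle z\rangle$. Take a finite generating graphing $\Phi$ as in Remark \ref{finite}. Subdivide its edges into edges labelled by elements of $B$ or of $H$. This gives a finite measure space $(V,\nu)$ containing $X$, a projection $V\to X$, and graphings $\Phi_B,\Phi_H$ on $V$ with
\[ \Cost(\Phi_B)+\Cost(\Phi_H)=\Cost(\Phi)+\nu(V)-1. \]
Denote pullbacks of orbit relations to $V$ by a superscript $V$. Then $\Phi_B$ and $\Phi_H$ generate $\R_\Lambda^V$.

Let $\cS_0$ be equality on $V$. Put $\cS_{j+1}=\R_{J'}^V\cap(\cS_j\vee\Phi_B)$ for even $j$, and use $\Phi_H$ instead for odd $j$. Let $\cS=\bigcup\cS_j$. Both $\cS\vee\Phi_B$ and $\cS\vee\Phi_H$ meet $\R_{J'}^V$ exactly in $\cS$.

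Join two $\R_B^V$-related points by a shortest chain of steps from these two relations. If the chain had length at least two, its steps would alternate and none would lie in $\R_{J'}^V$. This contradicts freeness and the normal form theorem for amalgams. Hence $\cS\vee\Phi_B=\R_B^V$ and $\cS=\R_{J'}^V$. Since $J'$ is infinite, $\kappa(\cS_j)\to0$.

Put $A_j=\delta(\cS_j\vee\Phi_B;\cS_j)$ and $A_j'=\delta(\cS_j\vee\Phi_H;\cS_j)$. In passing from $j$ to $j+1$ neither number increases. By Lemma \ref{kappa}, one of them drops by at least $\kappa(\cS_j)-\kappa(\cS_{j+1})$. As $\kappa(\cS_0)=\nu(V)$, we get
\[ A_j\le\Cost(\Phi)-1+\kappa(\cS_j). \]
Take a graphing that nearly realises $A_j$, project it to $X$, and add the generator edges of $B$ that are not in $\cS_j\vee\Phi_B$. The result generates $\R_B$ relative to $\R_{J'}$. The added cost tends to $0$ as $j\to\infty$, which proves the inequality.
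\end{proof}

\section{Small sets in Bernoulli shifts}\label{small}

From now on $X$ is the Bernoulli shift of $\Lambda$. Its restriction to a subgroup is isomorphic to the Bernoulli shift of that subgroup. We use the Bernoulli property only through the two lemmas below.

\begin{lemma}\label{spectral}
Let $g_1,\dots,g_\ell\in B$ be such that $g_1^{-1}g_2,\ g_2^{-1}g_3,\dots,g_{\ell-1}^{-1}g_\ell$ is a free family, where $\ell\ge2$. If $\mu(D)\le1/2$, then
\[ \mu\{x\mid xg_j\in D\text{ for all }j\}\le16\mu(D)/\ell. \]
\end{lemma}
\begin{proof}
The elements $g_1^{-1}g_j$ with $j\ge2$ also form a free family. By Akemann and Ostrand \cite{AO}, the sum $\sum_jg_j$ then has norm $2\sqrt{\ell-1}$ in the regular representation. The Koopman representation on $L^2(X)\ominus\mathbb C$ is contained in a multiple of the regular representation. So the set $\Omega$ in the statement satisfies
\[ \ell\mu(\Omega)=\sum_j\mu(\Omega\cap Dg_j^{-1})\le\ell\mu(\Omega)\mu(D)+2\sqrt{\ell\mu(\Omega)\mu(D)}. \]
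Since $\mu(D)\le1/2$, rearranging gives the claim.
\end{proof}

The second lemma says that sparse factor of IID subsets of a tree span few edges, in the spirit of \cite{CHV}. We need a version in which the vertices have types. It rests on the following inequality, in which $H$ denotes Shannon entropy and $I$ mutual information.

\begin{theorem}[Backhausz, Gerencs\'er, Harangi, {\cite[Theorem 1]{BGH}}]\label{entropy}
Let $G$ be a finite connected simple graph. Let $\xi$ be a finite-valued factor of IID process on the vertices of its universal cover, equivariant under the covering transformations. Then
\[ \sum_{\{a,b\}\in E(G)}I(\xi_a;\xi_b)\le\sum_{a\in V(G)}H(\xi_a), \]
where each term is computed at a lift of the edge or vertex.
\end{theorem}

In \cite{BGH} this is written in the equivalent form $\sum H(\xi_a,\xi_b)\ge\sum(\deg a-1)H(\xi_a)$.

We give $X\times Q_{k_n}$ the product of $\mu$ with counting measure, written $|\cdot|$. The group $F$ acts on this space by $(x,a)g=(xg,a^g)$.

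\begin{lemma}\label{sparse}
If $W\subset X\times Q_{k_n}$ is Borel and $|W|\le M$, then
\[ \sum_{c\in\cC_n}|W\cap Wc^{-1}|\le3|W|. \]
\end{lemma}
\begin{proof}
Put $d=|\cC_n|$ and let $G$ be the Schreier graph from (c). It is simple and $2d$-regular. We regard $W$ as a graph lying over $G$, so that the left-hand side is the measure of its edge set.

Call $a\in Q_{k_n}$ \emph{heavy} if the fibre of $W$ over $a$ has measure at least $\exp(-4d-3)$. There are at most $M\exp(4d+3)$ heavy vertices. In a cycle all of whose edges have a heavy endpoint, at least half of the vertices are heavy. So by (c), the edges of $G$ with a heavy endpoint form a forest. Each edge of a finite forest can be assigned one of its endpoints injectively. The edges of $W$ over this forest therefore have measure at most $|W|$.

Now consider the part of $W$ over the other vertices. Repeatedly delete all its points of degree at most $2$. The deleted edges have total measure at most $2|W|$. What remains in the limit is a Borel set $W'$ in which every point has degree at least $3$. It suffices to show that $W'$ is null.

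Let $\omega_a$ be the measure of the fibre of $W'$ over $a$. We leave out the terms with $\omega_a=0$ below. For the others, $L_a=\log(1/\omega_a)\ge4d+3$. Let $\eta_{ab}$ be the measure of the edges of $W'$ over an edge $\{a,b\}$ of $G$. Then $\sum_b\eta_{ab}\ge3\omega_a$.

For a fixed address $a$, the map $g\mapsto a^g$ is a covering from the Cayley tree of $\langle\cC_n\rangle$ onto a component of $G$. The process $\xi_g=\mathbf 1_{W'}(xg,a^g)$ satisfies the hypotheses of Theorem \ref{entropy}. We apply that theorem to each component and add the results.

Mutual information is a sum of non-negative terms $\pi\log(\pi/\pi')-\pi+\pi'$, where $\pi$ is a joint probability and $\pi'$ is the product of the marginals. Keep only the term in which both indicators equal $1$, and write $\eta=\eta_{ab}$. Using $\eta\log(\eta/\omega)\ge-\omega$ and $\eta\le(\omega_a+\omega_b)/2$, we obtain
\begin{align*}
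I(\xi_a;\xi_b)&\ge\eta\log\frac{\eta}{\omega_a\omega_b}-\eta\\
&=\frac\eta2(L_a+L_b)+\frac\eta2\log\frac\eta{\omega_a}+\frac\eta2\log\frac\eta{\omega_b}-\eta\\
&\ge\frac\eta2(L_a+L_b)-\omega_a-\omega_b.
\end{align*}
Since $H(\xi_a)\le\omega_a(L_a+1)$, Theorem \ref{entropy} gives
\[ \sum_a\omega_a\left(\tfrac32L_a-2d\right)\le\sum_a\omega_a(L_a+1). \]
But $\frac12L_a>2d+1$ whenever $\omega_a>0$. Hence all $\omega_a$ vanish.
\end{proof}

\section{The Bernoulli shift of $\Lambda$ has large cost}\label{fold}

We turn a cheap graphing into a labelled graph and fold it. Folding does not decrease the Euler characteristic. On the other hand, the folding has to pass through a stage at which only a small part of the graph has collapsed. We show that at this stage the Euler characteristic would be too negative.

Assume for a contradiction that $\delta(\R_B;\R_{J'})<M/24$. By Remark \ref{finite} there are a finite set $\Sigma$ of words $\sigma'(P,a)$ and a graphing $\Phi$ of cost
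\[ \epsilon<M/24, \]
consisting of finitely many restrictions of non-trivial elements of $B$, such that $u$, $v$, $\Sigma$ and $\Phi$ generate $\R_B$. We may assume that $\Sigma$ contains all the words $\sigma'$ of stage $1$. Then $|\Sigma|\ge M$, and every letter occurs at least twice in $\Sigma$.

Let $\cX$ be the graph on $X$ with an edge labelled $s$ from $x$ to $xs$ for every $s\in S$. Its vertices and its edges labelled $u$ or $v$ form the \emph{base}. We build a graph $Y$ from the base by attaching paths with new interior vertices:
\begin{enumerate}
\item for every $x\in X$ and $\sigma'\in\Sigma$, a path labelled $\sigma'$ from $x$ to $x\sigma'$, which we call an \emph{arc};
\item for every edge $(x,xg)$ of $\Phi$, a path labelled by the reduced word $g$.
\end{enumerate}
There is a label-preserving map $Y\to\cX$ with fibres of bounded size. By a \emph{quotient} of $Y$ we mean a Borel quotient graph $Z$ through which this map factors. The base embeds in every quotient.

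Sets of vertices, edges or finite paths are measured by counting those that start over $x\in X$ and integrating over $x$. We write $|\cdot|$ for this measure. Since the action preserves $\mu$, a Borel map between such sets that stays within orbits cannot increase measure, and it preserves measure if it is injective. For a subgraph $Z'$ of a quotient that contains the base, put
\[ \rho(Z')=|\text{edges of $Z'$ outside the base}|-|\text{vertices of $Z'$ outside the base}|. \]
Thus $\rho(Y)=|\Sigma|+\epsilon$. Suppose that $Z''\subset Z'$ both contain the base, and that every vertex of $Z'$ is connected to $X$ within $Z'$. Then
\begin{equation}\label{mono}
\rho(Z'')\le\rho(Z').
\end{equation}
To see this, assign to each vertex outside $Z''$ the first edge of a shortest path to $Z''$. This is an injection into the edges outside $Z''$.

An edge of an arc is \emph{shared} in a quotient $Z$ if it is identified with a base edge or with another edge of an arc. An arc is \emph{covered} if all its edges are shared. Let $\alpha(Z)$ be the measure of the set of covered arcs.

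\begin{lemma}\label{gap}
Let $Z$ be a quotient of $Y$ with $\rho(Z)\le|\Sigma|+\epsilon$. If $\alpha(Z)\le M/24$, then $\alpha(Z)\le\epsilon$.
\end{lemma}
\begin{proof}
Write $\alpha=\alpha(Z)$.

\medskip\noindent\emph{Step 1: a subgraph with few branch points.}
Let $Z_1\subset Z$ be the union of the base and the images of the arcs. Delete one unshared edge from each uncovered arc, and call the result $Z_2$. By \eqref{mono},
\[ \rho(Z_2)=\rho(Z_1)-(|\Sigma|-\alpha)\le\alpha+\epsilon. \]
Every arc has lost at most one edge, so every vertex of $Z_2$ is still connected to $X$. Let $K$ be the union of the base and all non-backtracking paths in $Z_2$ with both ends in $X$. Arcs have reduced labels, so $K$ contains all covered arcs. Writing $\rho=\rho(K)$ and using \eqref{mono} again, we have
\begin{equation}\label{rho}
\rho\le\alpha+\epsilon\le M/12.
\end{equation}

A \emph{node} is a point of $X$ or a vertex of degree at least $3$ in $K$. All other vertices of $K$ have degree $2$. A \emph{segment} is an oriented non-backtracking path of non-base edges in $K$ that runs from a node to a node and has no node in its interior. It is determined by its first oriented edge. If $\deg$ counts non-base edges, then
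\[ \rho=\int_X\frac{\deg}2+\int_{V(K)\setminus X}\left(\frac{\deg}2-1\right)\ge\frac16\int_{\text{nodes}}\deg. \]
So the set of segments has measure at most $6\rho$. We will show that $\alpha\le\rho/2$. Together with \eqref{rho} this gives $\alpha\le\epsilon$.

\medskip\noindent\emph{Step 2: covered arcs pass through many nodes.}
For $2\le i\le r$, the word $\sigma'(P,a)$ contains the subword
\[ m\,a_{i-1}^{-1}\,c_i\,t, \]
which we call its $i$-th \emph{signature}. A signature occurs exactly once in the whole family of words $\sigma'$. Indeed, an inverse address letter is followed by $u$ only at the start of a connector. The connector determines $P$ and $i$, and then $a_{i-1}$ determines $a$.

For $2\le i\le r-1$, the $i$-th \emph{stretch} of an arc is its subpath from the start of the $i$-th signature to the end of the $(i+1)$-th. Its label is $m\,a_{i-1}^{-1}c_i\,w(a_i)\,c_{i+1}t$. We claim that every stretch of a covered arc $\gamma$ has an interior node.

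Suppose that some stretch has none, and let $f$ be its first edge labelled $y_1$. It lies between the two signatures. It is shared, and it cannot be identified with a base edge. So it is identified with an edge $f'\ne f$ of some arc $\gamma'$. Both arcs cross this edge in the positive direction. At most one edge of $\gamma'$ was deleted, so the part of $\gamma'$ after $f'$ or the part before $f'$ lies in $Z_2$.

In the first case, follow $\gamma$ up to and including $f$, and continue along $\gamma'$. This is a non-backtracking path with both ends in $X$, so it lies in $K$. It can neither end nor leave the stretch at a vertex that is not a node. Hence $\gamma'$ follows $\gamma$ through the whole of the next signature. In the second case the same argument shows that $\gamma'$ follows $\gamma$ through the previous signature.

By uniqueness of signatures, the two arcs have the same label, and $f$ and $f'$ are in the same position. These edges lie over the same edge of $\cX$, so the arcs start at the same point. Thus $f=f'$, a contradiction.

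\medskip\noindent\emph{Step 3: arcs with a crowded subword.}
The $j$-th factor of $w(a)$ contains the subword
\[ y_j\,t^{jN_n}\,a\,m, \]
which we call a \emph{tag}. As a word, a tag determines $a$, hence the stage $n$, and hence $j$. An occurrence of $w(a)$ in a covered arc is \emph{crowded} if each of its tags has an interior node.

For $1\le k\le M$ we define $D_k\subset X$ as follows. Consider the segments whose first letter from $\{y_1,\dots,y_M\}^{\pm1}$ is $y_k^{-1}$. For each of them, put in $D_k$ the image of the vertex reached just after this letter. Then $\sum_k\mu(D_k)\le6\rho$. By \eqref{rho} we can fix $k$ with
\[ \mu(D_k)\le6\rho/M\le1/2. \]
If a tag that begins with $y_k$ has an interior node, then it starts over a point of $D_k$. One sees this by walking backwards from its first interior node.

Let $a\in Q_{k_n}$, and let $g_1,\dots,g_{\ell_n}$ be the prefixes of $w(a)$ that precede the tags beginning with $y_k$. A crowded occurrence that starts over $x$ has $xg_j\in D_k$ for all $j$. The word from the start of the $j$-th tag of $w(a)$ to the start of the next is
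\[ \left(y_jt^{jN_n}a\right)m^{N_n}\left(a^{-1}t^{(j+1)N_n}y_{j+1}^{N_n-1}\right). \]
These words form a free family by Lemma \ref{free}, with $s=m$ and $s'=t$. The elements $g_j^{-1}g_{j+1}$ are products of disjoint runs of $M$ of them, so they form a free family as well.

By Lemma \ref{spectral}, the points over which a crowded occurrence of $w(a)$ can start have measure at most $96\rho/\ell_n$. There are $|\cP_n||Q_{k_n}|$ words of stage $n$, each with $r$ positions. By (d), the covered arcs that contain a crowded occurrence have measure at most
\begin{equation}\label{crowded}
\sum_{n\ge1}r\,|\cP_n|\,|Q_{k_n}|\,\frac{96\rho}{\ell_n}=\frac\rho4.
\end{equation}

\medskip\noindent\emph{Step 4: the other covered arcs.}
A path labelled by a tag of stage $n$ determines a point $(x,a)\in X\times Q_{k_n}$. Here $a$ is the address in the tag, and $x$ is the starting point of the path labelled $w(a)$ in $\cX$ that has the image of the given path as one of its tags. For each segment, take the first tag or inverse tag that it reads, if there is one, and record the corresponding point. This gives sets $E_n\subset X\times Q_{k_n}$ with $\sum_n|E_n|\le6\rho$. Put
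\[ W_n=E_n\cup\{(xw(a),a)\mid(x,a)\in E_n\}. \]
Then $\sum_n|W_n|\le12\rho\le M$.

Let $\gamma$ be a covered arc of stage $n$ with no crowded occurrence. Let $x_i\in X$ be the point over which its subword $w(a_i)$ starts. We claim that $(x_i,a_i)\in E_n$ for $2\le i\le r-1$.

The $i$-th stretch has an interior node by Step 2. It also contains a tag without interior nodes, and all its tags belong to $w(a_i)$. Choose such a node and such a tag at the least possible distance along the stretch. The subpath from the node to the far end of the tag then has no interior node and contains no other complete tag. So it is the beginning of a segment, and the chosen tag or its inverse is the first one that this segment reads. This proves the claim.

For $3\le i\le r-1$ we have
\[ \bigl(x_{i-1}w(a_{i-1}),\,a_{i-1}\bigr)\,c_i=(x_i,a_i), \]
and both points lie in $W_n$. It is here that we use $a_i=a_{i-1}^{c_i}$, which distinguishes $\sigma'$ from $\sigma$. So $\gamma$ contributes $r-3$ of the edges counted in Lemma \ref{sparse}. Each such edge determines $\gamma$ and $i$: the connector gives $P$ and $i$, the address gives the label of $\gamma$, and $x_i$ gives its starting point. By Lemma \ref{sparse}, the arcs considered in this step have measure at most
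\[ \frac1{r-3}\sum_n3|W_n|\le\frac{36\rho}{147}\le\frac\rho4. \]
Together with \eqref{crowded}, this gives $\alpha\le\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Choose $\eta>0$ with $\epsilon+2\eta\le M/24$, and partition $X$ into finitely many Borel sets of measure at most $\eta$. Partition the edges of $Y$ into finitely many Borel families, each of which carries a single label and injects into $\cX$.

A \emph{move} is specified by two families with the same label $s$, a side (initial or terminal), and a part $X'$ of the partition. It acts on a quotient $Z$ as follows. Consider the $x\in X'$ for which both families have an edge over $(x,xs)$, and these edges are distinct in $Z$ but have the same endpoint on the chosen side. For all these $x$ simultaneously, identify the two edges and their other endpoints.

For each such $x$, one non-base edge and at most one non-base vertex disappear, and at most two edges of arcs become shared. So a move does not increase $\rho$, and it increases $\alpha$ by at most $2\eta$.

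There are finitely many moves. Start from $Y_0=Y$ and apply them cyclically, obtaining quotients $Y_1,Y_2,\dots$. We have $\alpha(Y_0)=0$. If $\alpha(Y_j)\le\epsilon$, then $\alpha(Y_{j+1})\le M/24$, and so $\alpha(Y_{j+1})\le\epsilon$ by Lemma \ref{gap}. Hence
\begin{equation}\label{stuck}
\alpha(Y_j)\le\epsilon\quad\text{for all }j.
\end{equation}

The fibres of $Y\to\cX$ are finite, so the identifications stabilise in each fibre. The limit $Y_\infty$ is folded, which means that its non-backtracking paths have reduced labels. Since $u$, $v$, $\Sigma$ and $\Phi$ generate $\R_B$, the base vertices $x$ and $xs$ are joined by such a path for every $s\in S$. By freeness of the action its label is $s$. So the base vertices span a full copy of $\cX$ in $Y_\infty$. As $Y_\infty$ is folded and every vertex is connected to $X$, it follows that $Y_\infty=\cX$.

Every letter occurs at least twice in $\Sigma$, so every arc is eventually covered. Therefore $\alpha(Y_j)\to|\Sigma|\ge M$. This contradicts \eqref{stuck}.
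\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The groups are torsion-free and residually finite by Lemma \ref{rf}. Part 1 is Theorem \ref{iso}. Part 2 and the first half of part 3 are Theorem \ref{price}. The bound for the Bernoulli shift of $\Lambda$ follows from Theorems \ref{amalgam} and \ref{relative}.
\end{proof}

\begin{remark}
Two questions are left open. The construction uses infinitely many relations, and we do not know whether fixed price $1$ is a quasi-isometry invariant of finitely presented groups. Also, every box space of $\Gamma$ has combinatorial cost $1$ by \cite{AT}, but our lower bound for $\Lambda$ is specific to the Bernoulli shift. We do not know whether $\Lambda$ has a box space of combinatorial cost greater than $1$.
\end{remark}

\end{document}
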